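\documentclass{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\pt}[1]{\par\smallskip\refstepcounter{subsection}{\bf\thesubsection. #1.}}
\newcommand{\pf}{{\sc Proof.} }
\newcommand{\epf}{\hfill$\square$\par\smallskip}
\def\R{\mathbb R}\def\Z{\mathbb Z}
\def\cV{\mathcal V}\def\cW{\mathcal W}\def\cI{\mathcal I}\def\cR{\mathcal R}
\def\cK{\mathcal K}\def\cM{\mathcal M}\def\cH{\mathcal H}\def\cA{\mathcal A}
\def\sA{\mathsf A}\def\p{\mathsf p}\def\eps{\varepsilon}
\def\la{\langle}\def\ra{\rangle}\def\ov{\overline}
\def\cl{\operatorname{cl}}\def\Tr{\operatorname{Tr}}
\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}

\begin{document}

\begin{center}
\bf\Large On super Liouville theory, the category of super Riemann surfaces, and vacuum blocks on doubles
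\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

{\small
We construct $N=1$ super Liouville theory for every central charge $c>3/2$, in the Neveu--Schwarz and Ramond sectors. The tensor of a pair of pants is given by the structure constants of Poghossian and Rashkov--Stanishkov. We show that the sewing of these tensors converges absolutely for every genus, complex structure and spin structure. Up to a scalar, the result does not depend on the decomposition into pants. In this way the representations of the semigroup of superannuli assemble into a projective representation of Segal's category of super Riemann surfaces. The proof compares the sewn tensor with the vacuum conformal block on the double of the surface.}

\bigskip

{\sf\noindent
1. Introduction\\
2. Preliminaries. Blocks and amplitudes\\
3. Gauss--Berezin estimates and two lemmas on sewing\\
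4. Vacuum blocks on doubles\\
5. Positivity\\
6. The degenerate field\\
7. Evaluation of the spectral measures\\
8. Proof of Theorem \ref{main}\\
9. Final remarks}

\section{Introduction}

\pt{The superalgebras and their modules}\label{modules}
The Neveu--Schwarz and Ramond superalgebras have even generators $L_n$, $n\in\Z$, and odd generators $G_r$, with $r\in\frac12+\Z$ and $r\in\Z$ respectively. The $L_n$ form a Virasoro algebra of central charge $c$, and
$$
[L_n,G_r]=(\tfrac n2-r)G_{n+r},\qquad
\{G_r,G_s\}=2L_{r+s}+\tfrac c3(r^2-\tfrac14)\delta_{r+s,0}.
$$
Throughout the paper
$$c=\tfrac32+3Q^2,\qquad Q=b+b^{-1}>0 .$$
So either $b>0$, or $|b|=1$ and $\Re b>0$.

Let $N_P$ be the Neveu--Schwarz Verma module of weight $h=Q^2/8+P^2/2$. Let $R_P$ be the Ramond Verma module generated by one vector $v$ with $G_0v=2^{-1/2}Pv$; it is not $\Z_2$-graded. We call $P$ the {\it momentum}. For $P>0$ put
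$$M^0_P=N_P,\qquad M^1_P=R_P\oplus R_{-P}.$$
The parity operator is denoted by $\p$. In $M_P^1$ it exchanges the two generators, and $v\in M_P^1$ means their normalized sum. In the other modules $v$ is the generator, and $\la A\ra$ is the matrix element of $A$ between generators. Let $\cV$ be the vacuum module, with vacuum $\Omega$. It is a vertex superalgebra and acts on all these modules by fields $Y(u,z)$.

By the determinant formulas \cite{MR}, the modules $N_P$, $R_P$ are irreducible unless $2iP=\pm(mb+n/b)$ with integers $m,n\ge1$. The modules $M^\nu_P$, $\cV$, and all Neveu--Schwarz Verma modules with $h>0$ are unitary.

\pt{The structure constants}
Let $\Gamma_b=\Gamma_{1/b}$ be the Barnes double gamma function. It has no zeros, its poles are $-mb-n/b$ with $m,n\ge0$, and $\Gamma_b(x+b)=\sqrt{2\pi}\,b^{bx-1/2}\Gamma_b(x)/\Gamma(bx)$. Put
$$
\Gamma_0(x)=\Gamma_b(\tfrac x2)\Gamma_b(\tfrac{x+Q}2),\qquad
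\Gamma_1(x)=\Gamma_b(\tfrac{x+b}2)\Gamma_b(\tfrac{x+1/b}2).
$$
These functions satisfy the relation
\begin{equation}\label{shift}
\Gamma_{1-j}(x+b)=\sqrt{2\pi}\,b^{(bx+j-1)/2}\,\Gamma_j(x)\big/\Gamma(\tfrac{bx+j}2),\qquad j=0,1,
\end{equation}
and the same relation with $1/b$ in place of $b$. Signs $\pm$ inside an argument of $\Gamma_j$ mean the product over all choices. Define
\begin{align}
C_j(P_1,P_2,P_3)&=2^j\,\frac{\Gamma_j(\frac Q2\pm iP_1\pm iP_2\pm iP_3)}{\prod_k\Gamma_0(Q\pm2iP_k)},\qquad j=0,1,\label{CNS}\\
C^R(p_1,P_2,p_3)&=\frac{\Gamma_1(\frac Q2\pm iP_2\pm i(p_1+p_3))\,\Gamma_0(\frac Q2\pm iP_2\pm i(p_1-p_3))}
{\Gamma_1(Q\pm2ip_1)\,\Gamma_0(Q\pm2iP_2)\,\Gamma_1(Q\pm2ip_3)},\label{CR}
\end{align}
and $\rho_\nu(P)=\Gamma_\nu(Q\pm2iP)/\Gamma_\nu(\pm2iP)$, that is,
$$
\rho_0(P)=4\sinh\pi bP\,\sinh\pi b^{-1}P,\qquad
\rho_1(P)=4\cosh\pi bP\,\cosh\pi b^{-1}P .
$$
For real nonzero momenta all these functions are positive. Up to normalization, they are the data of super Liouville theory proposed in \cite{RS}, \cite{Pog}; compare \cite{CMRTZ}, Sect.~2.

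We use two consequences of the Barnes asymptotic formula. Let $C$ be any of the constants \eqref{CNS}--\eqref{CR}, and let $T=2+\sum|P_k|$. Then
\begin{equation}\label{barnes}
\partial_{P_3}\log C=O(T\log T);\qquad
\log|C|=O(T^2)\ \text{ for bounded }P_1,P_2 .
\end{equation}
In the second estimate the terms of order $T^2\log T$ cancel. It remains valid for bounded imaginary shifts of the momenta, away from zeros and poles.

\pt{Purposes of the paper}
Neretin \cite{Ner} integrated the modules $N_P$ with real $P$ to the semigroup of contact superannuli, and raised the question of operators for other super Riemann surfaces. These modules are exactly the Neveu--Schwarz spectrum of super Liouville theory. So the natural goal is a conformal field theory in the sense of Segal \cite{Seg} with the state spaces
$$
\cH_0=\int^\oplus_{P>0}N_P\otimes N_P^*\,\rho_0\,dP,\qquad
\cH_1=\int^\oplus_{P\in\R}R_P\otimes R_P^*\,\rho_1\,dP .
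$$
The constants \eqref{CNS}--\eqref{CR} determine a tensor $\Theta_Y$ for each pair of pants $Y$. Cut a spin surface $\Sigma$ into pants and contract these tensors. We get a formal expression $Z_\Sigma$, the bootstrap integral. The precise definitions are in Subsect.~\ref{ampl}.

\begin{theorem}\label{main}
Let $c>3/2$. Let $\Sigma$ be a connected compact spin Riemann surface of negative Euler characteristic with analytically parametrized boundary.

{\rm a)} For any decomposition into pants, the series and integrals defining $Z_\Sigma$ converge absolutely. The result is continuous in the boundary momenta. It is a Hilbert--Schmidt tensor on the spaces $\cH_\nu$ of the boundary circles.

{\rm b)} Let $\partial\Sigma\ne\varnothing$. Then $Z_\Sigma\neq0$. Two decompositions give the same $Z_\Sigma$ up to a nonzero factor, which depends neither on the momenta nor on the states.

{\rm c)} The assignment $\Sigma\mapsto Z_\Sigma$ extends to bordered super Riemann surfaces over a Grassmann algebra. Together with the operators of superannuli, it takes sewing to contraction, up to invertible scalars.
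\end{theorem}

Part b) contains the crossing symmetry of four-point functions in all sectors and the modular covariance of one-point functions on the torus for all four spin structures; see Subsect.~\ref{crossing}.

\pt{Earlier work}
For bosonic Liouville theory with $c>25$, Segal's axioms were proved probabilistically by Guillarmou, Kupiainen, Rhodes and Vargas \cite{GKRV}; see also \cite{BGKRX}. Annuli are treated in \cite{Ner89}, \cite{HT1}, \cite{Ner}, the vacuum sector of a conformal net in genus zero in \cite{HT2}, and free fermions in \cite{Ten}.

For super Liouville theory, physicists have found braiding and modular kernels \cite{CHJ}, \cite{CMRTZ}, numerical tests of the bootstrap equations \cite{BBNZ}, \cite{CMRTZ}, an argument from three-dimensional supergravity \cite{Eb}, and an algorithm for blocks of any genus \cite{CWYZ}. I know of no published proof of convergence or of consistency in all genera.

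Several ideas below are borrowed. The boundary condition whose open states form the vacuum module is due to A.~and Al.~Zamolodchikov \cite{ZZ}; for its super version see \cite{FH}. In the rational case one boundary condition determines the closed theory \cite{FFRS}. That structure constants are special values of the fusion kernel is known in physics \cite{PS}. The positivity in Section \ref{s:pos} is that of Connes fusion \cite{Was}. Difference equations from a degenerate field go back to Teschner \cite{Tes}, and the hypergeometric equation we need appears in \cite{Pog}, \cite{FH}. No statement of these physical papers is assumed.

\pt{Structure of the paper}
Section \ref{s:prel} contains the definitions. In Section \ref{s:gauss} we estimate the simplest blocks by Gaussian tensors. In Section \ref{s:double} we use them to build a block $\cW$ on the double of a bordered surface. Its definition involves no pants.

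The main step is to expand the block $\cW$ of a pair of pants in the dual channel. Section \ref{s:pos} shows that an expansion with positive measures exists. Sections \ref{s:deg}--\ref{s:eval} show that the densities are \eqref{CNS}--\eqref{CR}. Positivity then gives convergence.

In Section \ref{s:proof} we close one boundary circle of $\Sigma$ and find that $Z_\Sigma$ turns into $\cW$. Since closing is injective, $Z_\Sigma$ is independent of the pants.

\section{Preliminaries. Blocks and amplitudes}\label{s:prel}

\pt{Surfaces}
A {\it surface} is a compact spin Riemann surface with a {\it chart} at each boundary circle $S$. A chart identifies a neighborhood of $S$ with $1\le|z|<1+\delta$. It also identifies spinors, i.e., sections of $K^{-1/2}$, with series $\eps=\sum\eps_rz^{r+1/2}(dz)^{-1/2}$. The circle has type $\nu=0$ if $r\in\frac12+\Z$, and type $\nu=1$ if $r\in\Z$. Put $G(\eps)=\sum\eps_rG_r$, and define $L(X)$ similarly for a vector field $X$.

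We {\it sew} two circles of the same type by the rule $zz'=1$, with a chosen lift to spinors. We {\it fill} a circle by attaching the disc $|z|<1$; its center is a {\it puncture}.

\pt{Blocks}
Label each circle by a module $M_P^\nu$ of its type, or by $\cV$ if $\nu=0$. A circle labelled by $\cV$ is a {\it hole}. A {\it block} is a linear functional $B$ on the graded tensor product of the labels that satisfies the Ward identity
$$B\circ\textstyle\sum_S G_S(\eps)=0$$
for all spinors on the filled surface with poles only at the punctures.

Let $\|B\|_R$ be the Hilbert norm of $B\circ R^{L_0}$, where $L_0$ is the total energy. We call $B$ {\it nuclear} if $\|B\|_R<\infty$ for some $R>1$. By Runge's theorem, the Ward identity then holds for all spinors holomorphic near the surface. Taking anticommutators, we get $B\circ\sum L_S(X)=\chi(X)B$ for holomorphic vector fields, where $\chi$ is independent of the labels. A family of blocks is {\it tame} if, for some $R>1$, the norm $\|B\|_R$ is bounded uniformly in the real momenta.

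Each label has an even bilinear form with $(v,v)=1$ that is invariant under the given lift of $z\mapsto1/z$. It identifies the label isometrically with its dual. Contraction by this form sends nuclear blocks to nuclear blocks on the sewn surface. Since $\Tr R^{-L_0}$ on $M^\nu_P$ has Gaussian decay in $P$, contraction and integration with $\rho_\nu(P)\,dP$ preserve tameness. For tame families all these sums and integrals converge absolutely, so their order is immaterial.

We write $A\doteq B$ if two families differ by a nonzero factor that is independent of momenta and vectors.

\pt{Spheres}
A {\it vertex operator} between two Verma modules is a family of forms $V(\eta,z)$, linear in $\eta\in N_{P_2}$, such that $V(L_{-1}\eta,z)=\partial_zV(\eta,z)$ and
$$
G(\eps)V(\eta,z)-(-1)^{|\eta|}V(\eta,z)G(\eps)=V(G(\eps)\eta,z).
$$
We do not require $V$ to be even. Up to the sign rule, vertex operators are the blocks on the sphere with punctures $0,z,\infty$. As usual, the Ward identity reduces them to finitely many free initial values:

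--- between Neveu--Schwarz modules there is a basis $V^0,V^1$, normalized by $\la V^j(G_{-1/2}^kv,1)\ra=\delta_{jk}$, where $k=0,1$;

--- from $R_p$ to $R_{p'}$ there is one operator $V_{p'p}$, with $\la V_{p'p}(v,1)\ra=1$.

\noindent
On monomial vectors these forms are polynomial in the momenta, of degree at most linear in the level. Let $V^\dagger$ be the vertex operator in the opposite direction with $V^\dagger(v,1)=V(v,1)^*$. Then $V^{j\dagger}=(-1)^jV^j$ and $V^\dagger_{p'p}=V_{pp'}$.

A labelled surface of genus zero is {\it elementary} if all its circles are holes, or if two circles carry the same $M_P^\nu$ and the others are holes. Its even blocks form a line. In standard coordinates this line is spanned by the matrix elements of $Y(u_1,z_1)\cdots Y(u_n,z_n)$.

A change of the spin coordinate at a puncture acts on the label through $\p$ and the $L_n$, $n\ge0$. We fix the phase of this operator so that it multiplies $v$ by a positive number. By filling the circles and changing coordinates, we transfer all the blocks above to arbitrary charts. The resulting blocks are called {\it normalized}.

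\pt{Mirror images}\label{mirror}
The mirror $\ov\Sigma$ has the conjugate complex structure, spin structure and charts. On a boundary circle, call a spinor real if its square is a nonnegative multiple of the oriented tangent vector. This gives a canonical way to glue $S$ to $\ov S$, which we call {\it closing} $S$.

The double of an arc with both ends on closed circles always has type $0$. Indeed, view a neighborhood of the arc as a strip. Its two sides have opposite orientations. So the two gluings differ by a sign, and spinors on the doubled strip are antiperiodic in the flat coordinate.

Let $S$ and $\ov S$ carry the label $M$. The form used for closing identifies $M\otimes M$ with operators in $M$. We write $B[X]$ for the value of a block on an operator $X$, so that closing gives $B[1]$. An operator in $M_P^1$ is {\it diagonal} if it preserves $R_P$ and $R_{-P}$. A block is {\it diagonal} at $S$ if it vanishes on operators that exchange them. In type $0$ all operators and blocks count as diagonal.

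\pt{Amplitudes}\label{ampl}
An {\it amplitude} is a family of even blocks on $\Sigma\sqcup\ov\Sigma$, or on a partial gluing of $\Sigma$ and $\ov\Sigma$, in which $S$ and $\ov S$ carry the same $M^\nu_P$. A tame diagonal amplitude is a Hilbert--Schmidt tensor on the spaces $\cH_\nu$. To {\it sew} amplitudes along a circle, we contract along it and along its mirror image, and then integrate over $P>0$ with $\rho_\nu\,dP$. We also put
$$\cl_SB=\int_0^\infty B[1]\,\rho_\nu(P)\,dP .$$

Let $Y$ be a pair of pants with circles $S_1,S_2,S_3$. If there are Ramond circles, let them be $S_1$ and $S_3$. Send the punctures to $0,1,\infty$. For an operator $X$ in the label of $S_3$ put, according to the type of $Y$,
\begin{align}
\Theta_Y[X]&=\sum_{j=0,1}C_j(P_1,P_2,P_3)\,V^{j\dagger}(\eta',1)\,X\,V^j(\eta,1),\label{thNS}\\
\Theta_Y[X]&=\sum_{p_1=\pm P_1,\ p_3=\pm P_3}C^R(p_1,P_2,p_3)\,V_{p_1p_3}(\eta',1)\,X\,V_{p_3p_1}(\eta,1).\label{thR}
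\end{align}
The right-hand side is a form in $\eta,\eta'$ and two vectors of the label of $S_1$. With the sign rule, it is an even block on two spheres. Identify the second sphere with the mirror of the first by $z\mapsto1/\ov z$, using the lift for which closing $S_3$ is the substitution $X=1$. Then pass to the charts of $Y$ and $\ov Y$. This defines the amplitude $\Theta_Y$.

Finally, cut $\Sigma$ into pants along analytic circles with charts. The amplitude $Z_\Sigma$ is obtained by sewing the $\Theta_Y$. To an annulus we assign its normalized block tensored with that of its mirror image, acting at each $P$ separately.

\section{Gauss--Berezin estimates and two lemmas on sewing}\label{s:gauss}

\pt{Elementary blocks}

\begin{proposition}\label{gauss}
Normalized elementary blocks are tame, locally uniformly in the geometry and in $Q$. With the generators inserted at the two circles that are not holes, the block is an entire function of $P$ with values in nuclear functionals.
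\end{proposition}

\pf Take free fields with $J(z)J(w)\sim(z-w)^{-2}$ and $\psi(z)\psi(w)\sim(z-w)^{-1}$. The formula $G=J\psi+iQ\,\partial\psi$ embeds $\cV$ in the vacuum Fock module $F$. It also identifies $M^\nu_P$ isometrically with the Fock module on which $J_0=P+iQ/2$. So our block is the restriction of a free field block.

{\it Comparison of norms on $\cV$.} The scalar products of $\cV$ and of $F$ can both be computed as correlation functions of a vector at the point $i$ and its reflection at $-i$. The reflection in the real axis acts on $F$ by $J\mapsto-J$, and it restricts to the reflection of $\cV$; compare \cite{BSM}. The two computations differ only in the passage from the disc coordinate to the half-plane coordinate. For $\cV$ this uses $L_1$, and for $F$ it uses $L_1^0=L_1+iQJ_1$. Hence, for some $s$ with $|s|=1$,
$$
\|u\|_{\cV}=\|e^{-sL_1^0}e^{sL_1}u\|_F=\Bigl\|\exp\Bigl(-iQ\sum_{n>0}s^nJ_n/n\Bigr)u\Bigr\|_F .
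$$
The inverse of this exponential, composed with $r^{L_0}$, is bounded for every $r<1$. So $\|u\|_F\le e^{o(N)}\|u\|_{\cV}$ on level $N$, and it suffices to estimate the Fock norm of the block.

{\it Fermions.} The fermionic factor is the exponential of a skew form. In the Ramond case it is combined with a linear form coming from $\psi_0$. The coefficients are Taylor coefficients of functions holomorphic near the closed filling discs, so they decrease exponentially. Hence this factor is nuclear. It does not depend on $P$.

{\it Bosons.} Evaluate the bosonic factor on the coherent vectors $\exp(\sum_n\lambda_{kn}J_{-n}/\sqrt n)v$, where $k$ numbers the circles. For $Q=0$ we get $\exp q(P,\lambda)$ with a quadratic form $q$. It obeys the Grunsky inequality $2\Re q\le|\lambda|^2$.

Let us recall why. Let $u$ be the harmonic function on the sphere with singular parts $\Re(\gamma_k\log z_k-\sum_n\lambda_{kn}z_k^{-n}/\sqrt n)$, where $\gamma_k\in\{0,\pm P\}$ are the charges. Let $u_k$ be harmonic in the $k$-th disc, with the same singularity, and zero on its boundary and outside. By Green's formula, the Dirichlet integral of $u-\sum u_k$ equals $2\pi(|\lambda|^2-2\Re q)$.

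Apply the inequality to discs enlarged by a factor $R>1$. This gives
$$\Re q\le\tfrac12\textstyle\sum R^{-2n}|\lambda_{kn}|^2-P^2\log R .$$
For $Q\ne0$ the exponent acquires terms of degree at most one in $(P,\lambda)$, with exponentially decreasing coefficients. The squared norm of the block is the Gaussian integral of the squared modulus of this function. Since $\prod(1-R^{-2n})^{-1}<\infty$, it is bounded uniformly in real $P$, and locally uniformly in complex $P$.

Finally, composing with $R_1^{L_0}$, for $R_1$ close to $1$, only enlarges the discs. \epf

\pt{Attaching an annulus}
The following fact is standard, see \cite{Hua}. We recall the argument, because independence of the momenta is essential.

\begin{lemma}\label{annulus}
Let $F$ be a nuclear normalized block, either elementary or given by a vertex operator. Sew to it the normalized block of an annulus. The result is the corresponding normalized block of the new surface, multiplied by $\varkappa\exp(i\sum\theta_kh_k)$. Here $h_k$ are the lowest weights of the labels, while $\varkappa\ne0$ and $\theta_k\in\R$ depend only on the geometry and on $c$.
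\end{lemma}

\pf For a thin round annulus the claim is obvious. Move its outer circle, with the chart, to the given position. The velocity is an analytic vector field $X=X'+X''$. Here $X'$ is holomorphic in the filling disc, and $X''$ is holomorphic on the rest of the sphere. We can arrange that $X'$ vanishes at the center of the disc, and that $X''$ vanishes at the other punctures that do not come from holes.

By its definition, a normalized block satisfies
$$\dot F=F\circ\Bigl(L_S(X')-\sum_{S'\ne S}L_{S'}(X'')+i\sum\dot\theta_kh_k\Bigr).$$
For a nuclear block, the Ward identity converts the first two terms into $L_S(X)$, and back, at the cost of a scalar independent of the labels. Apply this first to the annulus and then to the sewn block. The sewn block thus satisfies the displayed equation up to such a scalar. The equation closes on the finitely many vectors that determine a block, so its solution is unique. \epf

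Under reflection the $\theta_k$ change sign. All our operations are mirror symmetric, so these phases cancel.

\pt{Injectivity of sewing}

\begin{lemma}\label{inj}
Let two circles carry the same label. Let it range over the $M_P^1$, or over the irreducible unitary Neveu--Schwarz modules, with a $\sigma$-finite measure $m$. Fix the other labels. Let $B$ be a measurable family of blocks with $\int\|B\|_R\,dm<\infty$. Suppose that sewing the two circles gives a connected surface with boundary, and that $\int B[1]\,dm=0$. Then, for almost every label, $B[X]=0$ for all diagonal $X$.
\end{lemma}

\pf We claim that $\int B[u]\,dm=0$ whenever $u$ is a product of $n$ operators $G(\eps)$, $L(X)$ with fields analytic near the seam. Use induction on $n$. The sewn surface has a Stein neighborhood. So any field $f$ near the seam is the jump $f_+-f_-$ of a field holomorphic on the cut surface. The Ward identity expresses $B[fu]$ through $B[u]$, acted upon at the other circles, and through the value of $B$ on the supercommutator of $f_-$ with $u$. The latter is a sum of products of at most $n$ factors. This proves the claim.

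Apply it to $L_0^ku$, where $u$ is a monomial in the generators. The measure $\int B[1_{dE}(L_0)u]\,dm$ has a finite exponential moment, and all its moments vanish. So it is zero. Take densities with respect to a measure in $E$ that dominates all half-integer translates of $m$.

For almost every $E$ we get a linear relation, valid for all $u$. It involves finitely many pairwise nonisomorphic irreducible modules, namely those in which $E$ is an eigenvalue of $L_0$. By the Jacobson density theorem each term vanishes separately. \epf

\section{Vacuum blocks on doubles}\label{s:double}

\pt{The block $\cW$}
Let $\Sigma$ be connected. Declare a nonempty set of its boundary circles {\it free}, and form the double by closing them. We allow finitely many half-discs to be removed along the free circles. In the double they become holes, with symmetric charts.

A {\it cap} is an annulus with one labelled circle and one free circle, possibly with half-discs removed. A {\it cut system} is a set of disjoint arcs, with ends on free circles and analytic doubles, that cuts $\Sigma$ into discs and caps. The double of each piece is elementary, and the doubled arcs have type $0$. Label them by $\cV$ and contract the normalized blocks. Denote the result by $\cW(\Sigma)$.

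\begin{lemma}\label{open}
The amplitude $\cW(\Sigma)$ is tame and diagonal. Up to $\doteq$, it does not depend on the cut system. If the double has a boundary, then $\cW(\Sigma)\ne0$ for all momenta.
\end{lemma}

\pf Tameness follows from Proposition \ref{gauss}, and nonvanishing from Lemma \ref{inj} with a point mass. Closing the labelled circle of a cap gives a torus in which the doubled arc has type $0$. So the block of a cap has the form $X\mapsto\Tr(XA)$, where $A$ is built from the fields $Y(u,z)$ and annuli. Hence it is diagonal.

Any two cut systems are connected by adding and deleting arcs. Up to isotopy this follows from Harer's theorem \cite{Har}, \S1: the essential cut systems enumerate the cells of the product of a Teichm\"uller space and a simplex, which is connected. For discs and annuli the statement is obvious. An isotopy, a change of chart, or a passage over a hole is achieved by adding a parallel arc and deleting the old one.

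Deleting an arc joins a disc to another piece. The contracted block is a multiple of the normalized one. To find the multiple, insert $\Omega$ in all other holes. Then we are attaching an annulus to a hole, and Lemma \ref{annulus} applies. \epf

\pt{The Cardy identity}

\begin{lemma}\label{cardy}
Sew the amplitudes of two caps along their labelled circles. The result is $\doteq\cW(A)$, where $A$ is the resulting annulus with two free circles. In particular, $\cl_S\cW(\Sigma)\doteq\cW(\Sigma')$, where $\Sigma'$ is $\Sigma$ with $S$ declared free.
\end{lemma}

\pf Fill the holes. The double becomes a rectangular torus with punctures on its two real circles. After shrinking the holes, Lemmas \ref{annulus} and \ref{open} allow us to take all seams straight. We must then compare
$$
\int_0^\infty\rho_\nu(P)\,\Tr_{M^\nu_P}\bigl(\cdots q^{L_0-c/24}\bigr)\,dP
\qquad\text{and}\qquad
\Tr_{\cV}\bigl(\cdots\p^\nu\tilde q^{\,L_0-c/24}\bigr).
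$$
Here $q=e^{2\pi i\tau}$, $\tilde q=e^{-2\pi i/\tau}$, and the dots stand for fields of $\cV$.

Both expressions are meromorphic in the positions of the fields. The operator product expansion reduces them to the case of one field. The spin structure is even, so the Ward identities reduce that field to the vectors $L_{-2}^k\Omega$. Zhu's recursion \cite{Zhu}, \cite{DZ} expresses these insertions through $\tau$-derivatives of the trace without insertions. All these relations are the same for every module and are modular covariant. So it is enough to compare the characters
$$
q^{P^2/2}f_\nu(\tau)\qquad\text{and}\qquad
\bigl(\tilde q^{\,-Q^2/8}-(-1)^\nu\tilde q^{\,-(b-1/b)^2/8}\bigr)\tilde f_\nu(-1/\tau),
$$
where $f_0^2=\tilde f_0^2=\theta_3/\eta^3$, $f_1^2=2\theta_2/\eta^3$ and $\tilde f_1^2=\theta_4/\eta^3$. The required identity follows from
$$
(-i\tau)^{-1/2}\,\tilde q^{\,-a^2/2}=\int_\R\cosh(2\pi aP)\,q^{P^2/2}dP
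$$
and $\rho_\nu=2\cosh\pi QP-2(-1)^\nu\cosh\pi(b-1/b)P$. The last assertion is the case where one cap has width zero. \epf

\section{Positivity}\label{s:pos}

\pt{The identity block}
Let $Y$ be a pair of pants. Denote by $\cW_{12}$ its block $\cW$ with $S_3$ free. Fill $S_1$ and $S_2$, and map the result onto the unit disc so that the punctures go to $0$ and $x\in(0,1)$. We call $Y$ {\it round} if this map gives the chart of $S_3$.

The double is a sphere with punctures $0,x,1/x,\infty$. Up to the changes of coordinates, $\cW_{12}$ is the following form on the label of $S_1$, taken at $z_1=1/x$, $z_2=x$:
$$
\cI(\eta',z_1;\eta,z_2)=Y\bigl(\mathcal Y(\eta',z_1-z_2)\eta,\,z_2\bigr).
$$
Here $\mathcal Y:N_{P_2}\times N_{P_2}\to\cV$ is the intertwining operator with $\mathcal Y(v,z)v=z^{-2h_2}\Omega+\cdots$. By Proposition \ref{gauss}, $\cI$ is analytic for all $0<z_2<z_1$, and $\la\cI\ra$ is entire in the momentum of $S_1$.

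\begin{proposition}\label{measure}
Let all circles have type $0$, and let $P_1\ne P_2$. There are positive measures $\mu_0,\mu_1$ on $h>0$ such that
\begin{equation}\label{expand}
\cI(\eta',z_1;\eta,z_2)=\sum_j\int V^{j\dagger}(\eta',z_1)\,V^j(\eta,z_2)\,\mu_j(dh),
\end{equation}
where $h$ is the weight of the intermediate Verma module. The series and integrals converge absolutely for $|z_2|<|z_1|$.
\end{proposition}

\pt{The natural cone}
Let $H$ be the Hilbert completion of $\cV$; scalar products are antilinear on the left. Let $\cM$ be the von Neumann algebra generated by the $e^{iG(f)}$, with smooth real $f$ supported in the upper half-circle. Since $G(f)^2-L(f^2)$ is a scalar, and every real test function is a difference of squares, $\cM$ is the local algebra of the super-Virasoro net \cite{CKL}.

Let $J$ now denote the modular conjugation of $(\cM,\Omega)$. By \cite{CKL}, Theorem 2, the product of $J$ with the Klein operator commutes with $L_0,L_{\pm1}$ and reflects the local algebras by $z\mapsto\ov z$. The space of weight $3/2$ is a line and $\Omega$ is separating, so this product reflects the field $G$ up to sign. Thus $J=\vartheta$ on even vectors and $J=\pm i\vartheta$ on odd vectors, where $\vartheta$ is the conjugation that fixes $\Omega$ and commutes with the $G_r$.

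Let $\mathcal P_n$ be the closed convex cone generated by the matrices $(a_kJa_l\Omega)_{k,l\le n}$, with $a_k\in\cM$. It is the natural cone of $\cM\otimes\mathrm{Mat}_n$, and so it is {\it self-dual} \cite{Haa}.

Fix $w$ with $\Im w>0$ and $|w|>1$. Attach a module $M$, equal to $N_P$ or $\cV$, to the points $w,\ov w$ by the coordinate $\zeta=(z-w)/(z-\ov w)$. Let $\xi_1,\dots,\xi_n$ be either vectors of $M$ of the same parity, or M\"obius translates of $v$ to other such points $w_k$. By Proposition \ref{gauss} there are vectors $\alpha_{kl}\in H$ with
$$\la\alpha_{kl},u\ra=\la\xi_k',Y(u)\,\xi_l'\ra\Big|_{\xi_k'=\xi_l,\ \xi_l'=\xi_k}=\la\xi_l,Y(u)\,\xi_k\ra ,$$
where $u\in\cV$ is inserted at $z=0$.

\begin{lemma}\label{cone}
$(\alpha_{kl})\in\mathcal P_n$.
\end{lemma}

\pf By self-duality we must show that
\begin{equation}\label{pos}
\textstyle\sum_{k,l}\la\alpha_{kl},a_kJa_l\Omega\ra\ge0\qquad\text{for }a_k\in\cM .
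\end{equation}

{\it Point fields.} Take distinct points in the upper half-disc. The reflection in the real axis is $\zeta\mapsto1/\ov\zeta$, which defines the scalar product of $M$. Hence
$$
\la\alpha_{kl},\,G(z_1)\cdots G(z_r)\,J\,G(z_1')\cdots G(z_s')\Omega\ra
$$
equals the scalar product of the vectors $G(z_1')\cdots G(z'_s)\xi_l$ and $G(z_1)\cdots G(z_r)\xi_k$, up to a phase. Both expressions vanish unless $r\equiv s\pmod2$. Reordering the anticommuting fields shows that the phase is $1$ for even $s$. For odd $s$ it is a sign independent of $M,r,s$. The case $M=\cV$, $\xi_k=\Omega$ shows that this sign is $+$.

Now let the points tend to the unit circle in radial order, and smear. We get \eqref{pos} for all polynomials $a_k$ in the $G(f)$.

{\it Exponentials.} Here we use that the supercurrent has order $1/2$. The relation for $\{G_r,G_{-r}\}$ gives $\|G_ru\|\le C(1+|r|)\|(1+L_0)^{1/2}u\|$. Take $f$ with Fourier coefficients $O(\exp(-|r|^{3/4}))$. Such $f$ are dense among test functions on the half-circle, so their exponentials generate $\cM$. For the norms $\|u\|_s=\|\exp(sL_0^{2/3})u\|$ we obtain
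$$\|G(f)u\|_{s-\delta}\le C\delta^{-3/4}\|u\|_s,\qquad 0<\delta\le s\le1 .$$
The same holds for $JG(f)J$. So a product of $N$ such operators, taken from a fixed finite set, sends $\Omega$ to a vector of norm at most $C^NN^{3N/4}$.

Therefore, if the $a_k$ are linear combinations of words in the $e^{iG(f)}$, the exponential series for $a_kJa_l\Omega$ converge absolutely. This gives \eqref{pos} for such $a_k$. Kaplansky's density theorem gives it for all of $\cM$. \epf

\pt{Proof of Proposition \ref{measure}}
Take $\xi_k\in N_{P_1}$ and $x_k\in(0,1)$. Map the unit disc onto the upper half-plane so that $0$ goes to a point $w$ as above and the $x_k$ go into the upper half-disc. Apply Lemma \ref{cone} to the $\xi_k$. Apply it also to the translates of $v\in N_{P_2}$ to the inverses, in the unit circle, of the images of the $x_k$. The scalar product of the two resulting elements of $\mathcal P_n$ is nonnegative. Thus the kernel
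$$x_l^{-2h_2}\,\la\xi_l,\cI(v,1/x_l;v,x_k)\,\xi_k\ra$$
is positive definite. (Vectors $\xi$ of opposite parity are orthogonal for it.) Let $\cK$ be its Hilbert space, spanned by vectors that we denote by $V(x)\xi$.

The function $V(x)G(z_1)\cdots G(z_n)v$ is defined for small $z_k$. Its Gram kernel is rational. So it continues to all distinct $z_k$ in the unit disc, different from $0$ and $x$. Contour integrals near the unit circle now define an action of the superalgebra on a dense subspace of $\cK$. Moving the contour across the circle gives $G_r^*=G_{-r}$. The vectors $W(x)=x^{h_1+h_2}V(x)v$ satisfy
\begin{equation}\label{wardW}
L_0W=x\partial_xW,\quad L_nW=x^n(L_0+nh_2-h_1)W,\quad G_rW=x^{r-1/2}G_{1/2}W
\end{equation}
for $n,r>0$. Replace $\cK$ by the closed span of their descendants.

By the first equation, the descendants are analytic vectors of the symmetric operator $L_0\ge0$. So $L_0$ is essentially self-adjoint. The $G_r$ are bounded relative to $(1+L_0)^{1/2}$ and shift the spectral subspaces. Let $\cK^0$ be the common kernel of the $G_r$, $r>0$. Induction over energy intervals of length $1/2$ shows that the descendants of $\cK^0$ are dense. Thus $\cK$ is a direct integral of unitary highest weight modules over the spectrum of $L_0$ in $\cK^0$. The vacuum module does not occur, by \eqref{wardW} with $n=1$ and $h_1\ne h_2$.

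By \eqref{wardW}, $W$ is determined by the projections of $W$ and $G_{1/2}W$ to $\cK^0$. The recursion is the one that defines $V^0$ and $V^1$. The two projections have opposite parities, so they are orthogonal. Their spectral measures, divided by the powers of $x$, are $\mu_0$ and $\mu_1$. Parseval's identity gives \eqref{expand} between the generators, for $\eta,\eta'\in\{v,G_{-1/2}v\}$. The Ward identities express all other matrix elements through derivatives of these. \epf

\pt{Two consequences}
Let $Y$ be round. Evaluate \eqref{expand} on $\eta\otimes\xi$ and its mirror image. Up to a phase we get $\sum_j\int\|V^j(\eta)\xi\|^2d\mu_j$. Sum over an orthonormal basis, and use the tameness of $\cW_{12}$ for a slightly smaller round pair of pants. This gives
\begin{equation}\label{L1}
\sum_j\int\|V^j_Y\|_R^2\,d\mu_j\le\mathrm{const}
\end{equation}
for some $R>1$, uniformly in $P_1,P_2$ and locally uniformly in $Q$. Here $V_Y^j$ is the normalized block on $Y$.

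\begin{lemma}\label{ac}
For every $P_2$ and almost every $P_1$, the measures $\mu_j$ are carried by the weights $h=Q^2/8+P^2/2$, $P>0$, and are absolutely continuous.
\end{lemma}

\pf Take $Y$ bounded by three Euclidean circles, with $S_1$ and $S_3$ concentric. By Lemma \ref{cardy},
\begin{equation}\label{twocaps}
\cl_{S_1}\cW_{12}\doteq\cl_{S_3}\cW_{32}.
\end{equation}
Substitute \eqref{expand} on the left. The $\mu_j$ depend measurably on $P_1$, since they are found from $\cI$ by Laplace inversion and a triangular recursion. Now both sides are integrals of blocks closed along $S_3$, and the measure on the right is $\rho_0\,dP_3$.

By \eqref{L1} and Lemma \ref{inj} at $S_3$, the parts of the $\mu_j$ that are singular with respect to $dP_3$ can contribute to the left side only through their average over $P_1$. More precisely, the total mass
$$
\bar\mu(dh)=\int\rho_0(P_1)\,dP_1\sum_j\|V^j_Y\|^2\,\mu_j(dh)
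$$
is absolutely continuous. Indeed, let $E$ be a set of weights that is null for $dP_3$. By Lemma \ref{inj} at $S_3$, its contribution to the left side of \eqref{twocaps} is zero. By Lemma \ref{inj} at $S_1$, its contribution to \eqref{expand} is zero for almost every $P_1$. By positivity, $\mu_j(E)=0$ for almost every $P_1$.

Apply this to $E=(0,Q^2/8]$. For almost every $P_1$ the $\mu_j$ are carried by $P>0$. This is the only part of the lemma used in Subsect.~\ref{diffeq}. There the $\mu_j$ are treated as measures, and their absolute continuity follows from Subsect.~\ref{period}. \epf

\section{The degenerate field}\label{s:deg}

In this section and the next we use the variables $a=iP$ and $t=ip$. We write $N(a)$, $R(t)$ for $N_P$, $R_p$. Put $\beta=1/(i\sqrt2)$, so that $G_0v=\beta tv$ in $R(t)$. The numbers $a,a_1,a_2$ are imaginary and nonzero. Define
$$
e(a)=\tfrac b2(\tfrac Q2-a),\qquad g(a)=\Gamma(\tfrac{bQ}2+ba),\qquad
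E_j(s)=\prod_\pm\Gamma\bigl(\tfrac j2+\tfrac b2(\tfrac Q2+s\pm a_2)\bigr)^{-1}.
$$

\pt{The operators $\Phi$}
Fix $\sigma=\pm1$. Put $\lambda=\sigma\beta(b+\frac1{2b})$ and $\gamma=2b^2/(1+2b^2)$, so that $\gamma\lambda=\sigma\beta b$. Consider the graded Ramond Verma module with ground vectors $\phi_0$ (even) and $\phi_1=G_0\phi_0$, where $G_0^2=\lambda^2$. Applying $L_1$ and $G_1$, one checks that the vectors $(L_{-1}-\gamma G_{-1}G_0)\phi_k$ are singular.

Place this module at a point $y<0$. A three-point block gives operators $\Phi(\phi,y)$ from $N(a)$ to $R(t)$, and it is freely determined by the two numbers $\la\Phi(\phi_k,y)\ra$. Take $t=\sigma(a+b/2)$ and $\la\Phi(\phi_k,y)\ra=\lambda^k(-y)^{e(a)}$; the exponent is the one required by the weights. For $\eps=f(z)(z-y)^{-1/2}$, with a Laurent polynomial $f$, the Ward identity reads
\begin{equation}\label{wardPhi}
G(\eps)\Phi(\phi_k)-(-1)^k\Phi(\phi_k)G(\eps)=\Phi\bigl((f(y)G_{-1}+f'(y)G_0)\phi_k\bigr).
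\end{equation}
Take $f=z$. The block vanishes on the singular vectors precisely when $e(a)=\gamma\lambda(\beta t-\lambda)$, and this equality holds.

Write $\Phi^\sigma_a(y)=\Phi(\phi_0,y)$. Then $\Phi(\phi_1)=\lambda\Phi^\sigma_a\p$. Indeed, let $\iota$ be the module endomorphism that equals $G_0$ on the ground vectors. Then $\Phi(\iota\phi)\p$ is a block with the same initial values as $\lambda\Phi(\phi)$.

Let $\mathcal X(\eta)$ be a product of vertex operators at points $z_k$, or the form $\cI$, and suppose that it is even. Put $\Psi(\eta)=\la\Phi_a^\sigma(y)\mathcal X(\eta)\ra$. Formula \eqref{wardPhi} with $k=1$, $f=z$ gives
\begin{equation}\label{BPZ}
y\partial_y\Psi=\Psi\circ\bigl(m-\tfrac12\sigma bt\,\p+\sigma\beta b\,\p D\bigr),\qquad m=\tfrac14(1+2b^2).
\end{equation}
Here $D$ is the action of $G(\eps)$, $\eps=z(z-y)^{-1/2}$, on $\eta$. On descendants under $G_{-1/2}$ it equals $\sum_k(\eps(z_k)G^{(k)}_{-1/2}+\eps'(z_k)G^{(k)}_{1/2})$. For odd $\mathcal X$ one replaces $\sigma$ by $-\sigma$ in \eqref{BPZ}. The same equation holds when $\Phi^\sigma$ stands to the right of the vertex operators, with $t$ the leftmost momentum.

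\pt{Braiding}

\begin{lemma}\label{braid}
Let $V^j$ act from $N(a_1)$ to $N(a)$, with $\eta\in N(a_2)$ and $z>0$. Continuation from $y=-\infty$ to $y=-0$ sends $\Phi^\sigma_a(y)V^j(\eta,z)$ to
$$
\Bigl(\frac{\sigma ib}{\sqrt2}\Bigr)^{j}\sum_{a'=\pm a_1}g(a)\,\Gamma(ba')\,E_j(a+a')\;V(\eta,z)\,\Phi_{a'}^{(-1)^j\sigma}(y),
$$
where $V$ is the vertex operator between the relevant Ramond modules.
\end{lemma}

\pf By the Ward identities, it suffices to consider $f=\Psi(v)$, since \eqref{BPZ} expresses $\Psi(G_{-1/2}v)$ through $f$. Put $s=(-1)^j\sigma t=(-1)^j(a+b/2)$ and $d=y\partial_y$. The function $f$ is homogeneous in $(y,z)$ of degree $\delta=2m^2/b^2-s^2/2-h_1-h_2$. Eliminating the second component, we get at $z=1$
$$
\Bigl(d-m-\frac{bs}2-\frac y{2(1-y)}\Bigr)\Bigl(d-m+\frac{bs}2\Bigr)f
=\frac{b^2}2\Bigl(\frac{\delta+2h_2-d}{1-y}-\frac{h_2}{(1-y)^2}\Bigr)f .
$$
This is a Riemann equation. Its exponents are $e(\pm a_1)$ at $0$ and $e(\pm a_2)$ at $1$. At infinity the solutions grow with the powers $m-bs/2$ and $m+bs/2-1/2$.

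Our solution has the power $A=e(a)-j/2$. If $A'$ is the other power, then $1+A'-A=j+b(Q/2+a)$. By Gauss's connection formula, the solution $(-y)^A(1+\cdots)$ contains $(-y)^{e(a')}$ with the coefficient
$$
\frac{\Gamma(1+A'-A)\,\Gamma(ba')}{\prod_\pm\Gamma(e(-a')+e(\pm a_2)-A)}
=\Gamma\bigl(j+b(\tfrac Q2+a)\bigr)\Gamma(ba')E_j(a+a').
$$
For $j=0$ the leading coefficient of $f$ is $1$. For $j=1$ we have $V^1(v,1)v=(2h)^{-1}G_{-1/2}v+\cdots$, where $2h=Q^2/4-a^2$. Formula \eqref{wardPhi} with $f=1$ gives $\la\Phi_a^\sigma G_{-1/2}\ra=e(a)(\sigma\beta b)^{-1}(-y)^{e(a)-1/2}$. So the leading coefficient is $\sigma i/(\sqrt2\,(Q/2+a))$, and the lemma follows. \epf

\pt{Two local operators}
Let $\psi$ be a germ of a holomorphic function of $(z_1,z_2)$ with four components, indexed by $\eta',\eta\in\{v,G_{-1/2}v\}$. Suppose that its two odd components vanish. Regard \eqref{BPZ}, with $\sigma=1$ and $t=t_1:=a_1+b/2$, as a system for such four-vectors, replacing $L_{-1}$ by derivatives.

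In $D$ a derivative occurs only when the number of factors $G_{-1/2}$ in the index goes up. So a product of $n$ operators $D$ contains at most $n/2+1$ derivatives. By the Cauchy inequalities, its norm from a polydisc to a polydisc smaller by $\delta$ is at most $C^n(n/\delta)^{n/2+1}$. After division by $n!$ these bounds are summable for every $\delta>0$. This has two consequences.

First, there is a unique solution $\Psi=\sum_{k\ge0}\psi_k(-y)^{e(a_1)-k/2}$ with $\psi_0=\psi$, and it converges for large $|y|$. Indeed, $D=O(|y|^{-1/2})$. The recursion for $\psi_k$ divides by $k/2$ on even components and by $k/2+bt_1$ on odd ones. Both numbers are at least $\mathrm{const}\cdot k$ in modulus.

Second, the Picard series continues $\Psi$ along any path in $y$ that avoids $0,z_1,z_2$, with an arbitrarily small loss of the domain in $(z_1,z_2)$.

Continue $\Psi$ along the negative axis to small $y$. Let $\sA_\pm\psi$ be the coefficient of $(-y)^{e(\pm a_1)}$. We extract it by applying the linear polynomial in the monodromy around $y=0$ that separates the two exponents, and then a Cauchy integral. Thus $\sA_\pm$ are {\it continuous linear operators on germs}. If we deform the path along with $z_1,z_2$, they commute with analytic continuation in these variables.

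Put $\cR_\pm(t)=\la V(\eta',z_1)V(\eta,z_2)\ra$, where the three Ramond momenta are $t_1$, $t$ and $\pm a_1+b/2$, from left to right.

\begin{lemma}\label{arcs}
Let the outer modules be $N(a_1)$. Then
\begin{equation}\label{arcI}
\sA_-\la\cI\ra=0,\qquad \sA_+\la\cI\ra=\la\cI\ra_{R(t_1)} .
\end{equation}
For the intermediate module $N_P$,
\begin{multline}\label{arcV}
\sA_\pm\la V^{j\dagger}V^j\ra=g(a_1)\Gamma(\pm ba_1)\Bigl(-\frac{b^2}2\Bigr)^j\\
\times\sum_{a\in\{iP,-iP\}}g(a)\Gamma(ba)E_j(a+a_1)E_j(a\pm a_1)\,\cR_\pm\bigl((-1)^j(a+\tfrac b2)\bigr),
\end{multline}
where all signs $\pm$ are chosen alike.
\end{lemma}

\pf In both cases $\Psi$ is obtained by inserting $\Phi^+_{a_1}(y)$ on the left, by the uniqueness of the series.

Suppose that, for large $|y|$, the function $\Psi$ is a power of $z_2$ times a Laurent series in $z_2$. This is a statement about monodromy. So it persists when we continue in $y$, as long as $|z_2|<\min(|y|,|z_1|)$. The coefficients are Cauchy integrals and are continued term by term. The same applies to expansions in $z_1-z_2$ and in $1/z_1$.

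For $\cI$, expand in $z_1-z_2$. The coefficients are correlation functions of $\Phi(y)$ with fields $Y(u,z_2)$. By the Ward identity, these fields commute with $\Phi(y)$ under the continuation. This gives \eqref{arcI} near $z_1=z_2$, and hence for all $0<z_2<z_1$.

For $V^{j\dagger}V^j$, expand in $z_2$ and apply Lemma \ref{braid} to move $\Phi$ past $z_1$. Then expand in $1/z_1$ and apply it again. For $j=1$ the numerical factors are $-1$ from $V^{1\dagger}=-V^1$, then $ib/\sqrt2$, then $-ib/\sqrt2$. \epf

\section{Evaluation of the spectral measures}\label{s:eval}

\begin{theorem}\label{kernel}
There is a constant $K=K(b)>0$ such that, for every round pair of pants of either type and all momenta,
$$\cW_{12}=K\,\cl_{S_3}\Theta_Y ,$$
where $\cW_{12}$ is normalized as $\cI$. For every pair of pants, $\Theta_Y$ is tame and continuous in the momenta.
\end{theorem}

\pt{The difference equation}\label{diffeq}
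Take $P_1\neq P_2$ such that the $\mu_j$ are carried by $P>0$. Write $\mu_j=K_j(a)\rho_0C_j\,dP$, where for the moment the $K_j$ are even measures on $i\R\setminus0$. Let $\Pi$ be the strip $|\Re t|\le\frac12\Re b$, and put
$$
k(t)=\frac{b^{1-bQ/2}}{2\pi}\cdot
\frac{\Gamma_1(\frac{Q+b}2+t\pm a_1\pm a_2)\,\Gamma_0(\frac{Q+b}2-t\pm a_1\pm a_2)}
{\Gamma_0(b\pm2t)\,\Gamma_0(Q\pm2a_1)\,\Gamma_0(Q\pm2a_2)} .
$$
This function is holomorphic on $\Pi$ and vanishes there only at $t=\pm b/2$.

Apply \eqref{shift} once to each of the four factors $\Gamma_j(\frac Q2+a\pm a_1\pm a_2)$ of $\rho_0C_j$, and twice to its factor $1/\Gamma_0(2a)$. We get
\begin{equation}\label{key}
(b^2/2)^j\,g(a)\Gamma(ba)E_j(a+a_1)E_j(a-a_1)\,\rho_0C_j=k\bigl((-1)^j(a+\tfrac b2)\bigr).
\end{equation}
Define $U$ on $\partial\Pi$ by $U(\frac b2+a)=K_0(a)$ and $U(-\frac b2+a)=K_1(a)$.

Set $z_1=1$, $z_2=x$, $\eta'=v$, and keep the two components $\eta=v,\,G_{-1/2}v$. Up to fixed powers of $x$,
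$$\cR_-(t)=x^{-t^2/2}\sum_{N\ge0}r_N(t)x^N,\qquad r_0(t)=\bigl(1,\ \beta t+\mathrm{const}\bigr).$$
By Subsect.~\ref{modules}, the $r_N$ are rational functions without poles in $\Pi$.

Apply $\sA_-$ to \eqref{expand}. Then apply $\mathsf M-e^{-\pi ib^2/4}$, where $\mathsf M$ is the monodromy around $x=0$. This multiplies $\cR_-(t)$ by $\omega(t)=e^{-\pi it^2}-e^{-\pi ib^2/4}$. By \eqref{arcI}, \eqref{arcV} and \eqref{key},
\begin{equation}\label{zero}
\sum_N\int_{\partial\Pi}x^{N-t^2/2}\,r_N(t)\,\nu(dt)=0,\qquad \nu=\omega kU\,dt .
\end{equation}

Let us check absolute convergence for small $x$. The two terms of \eqref{arcV} are eigenvectors of $\mathsf M$ with eigenvalues $e^{-\pi i(b/2\pm iP)^2}$. These coincide only at $P=0$, where $\omega$ vanishes. So each term, multiplied by $\omega$, is obtained from their sum by a polynomial in $\mathsf M$ of degree at most $2$, with coefficients bounded in $P$. Now use the continuity of $\sA_-$, the absolute convergence of \eqref{expand}, and the Cauchy inequalities in $x$.

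\pt{Periodicity}\label{period}
We claim that $\nu$ is the boundary value of a function holomorphic inside $\Pi$.

Put $w=-t^2/2$. The image of $\Pi$ is a closed parabolic region $\Pi'$. It is invariant under shifts to the right, and $\Re w$ is bounded below on it. Write $r_N(t)=(1,t)A_N(w)$, where the $2\times2$ matrices $A_N$ are holomorphic near $\Pi'$ and $A_0$ is invertible. Let $\vec\nu$ be the image of $(1,t)\nu$ in the $w$-plane.

Fix a small $x_0$. On distributions supported in $\Pi'$ consider the operator
$$\mathsf T:\ f(w)\longmapsto x_0^w\sum_Nf(w-N)A_N(w-N).$$
The sum is locally finite. The operator is invertible by triangularity, preserves local integrability, and commutes with $\ov\partial$. The same holds for its inverse.

By \eqref{zero}, $\mathsf T\vec\nu$ is a finite measure with zero Laplace transform. So its Cauchy transform vanishes for $\Re w\ll0$, and hence everywhere outside $\Pi'$. Thus $\mathsf T\vec\nu=\ov\partial F$ with a locally integrable $F$ supported in $\Pi'$. Therefore $\vec\nu=\ov\partial\,\mathsf T^{-1}F$. The two components of $\mathsf T^{-1}F$ give the odd and even parts of the required function of $t$. The claim is proved.

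So $U$ extends meromorphically into $\Pi$. Its poles lie among the zeros of $\omega k$. Since the $K_j$ are even, the boundary values are symmetric about the points $\pm b/2$. By Morera's theorem for distributions, $U$ extends meromorphically across both lines, with
$$U(\tfrac b2+a)=U(\tfrac b2-a),\qquad U(-\tfrac b2+a)=U(-\tfrac b2-a).$$
Hence $K_0$ and $K_1$ are meromorphic functions on $\mathbb C$, and
$$K_0(a\pm b)=K_1(a).$$
In particular, the $\mu_j$ are absolutely continuous. The problem is symmetric in $b$ and $1/b$, so also $K_0(a\pm1/b)=K_1(a)$. Thus $K_0$ has the periods $2b$ and $b-1/b$.

If $b>0$ and $b^2$ is irrational, the periods are dense in $\R$. So $K_0$ is constant.

Let $|b|=1$, $b\ne1$. Then $K_0$ is elliptic, and the period $b-1/b$ is vertical. Each vertical line contains only finitely many zeros of $\omega$, because they satisfy $\Im t^2=\Im b^2/4\ne0$. So $U$ has only finitely many poles on each vertical line of $\Pi$. By periodicity it has none, and again $K_0$ is constant.

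In both cases $K_0=K_1=K(P_1,P_2)>0$.

\pt{The constant}
Substitute this result in both sides of \eqref{twocaps}, and apply Lemma \ref{inj} at $S_3$ and at $S_1$. We get
$$K(P_1,P_2)\,\Theta_Y\doteq K(P_3,P_2)\,\Theta'_Y$$
almost everywhere, where $\Theta'_Y$ is defined with $S_1$ and $S_3$ exchanged. On the generators, $\Theta_Y$ and $\Theta'_Y$ have the same modulus, since $C_0$ is symmetric. So $K(P_1,P_2)$ does not depend on $P_1$.

Next, $(1-x)^{2h_2}\la\cI(v,1;v,x)\ra$ is symmetric in $P_1,P_2$. By \eqref{expand}, the part of its Laplace spectrum with energy below $Q^2/8+1/2$ is $\mu_0$. So $K(P_1,P_2)$ is symmetric, and therefore almost everywhere constant.

We reach the remaining momenta, and the $b>0$ with rational $b^2$, by a limit. By \eqref{L1}, the constants $K$ stay bounded, and the contribution of high energies to \eqref{expand} is uniformly small. By Proposition \ref{gauss}, $\cI$ is continuous in the parameters. So the identity passes to the limit along a subsequence. The limit of $K$ is nonzero since $\cI\ne0$. This proves the formula of Theorem \ref{kernel} in type $0$.

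\pt{Tameness}\label{tame}
We turn \eqref{L1} into a pointwise bound. Let $Y$ be round. Consider the component of $V^j_Y$ with three given levels of sum $N$. Its squared norm is $x^{2h_3}r(P_3)$. Here $r\ge0$ is a rational function without poles in $|\Im P_3|<Q/2$. Its degree $n$ is at most $e^{O(\sqrt N)}$, because the size of the Gram matrix has such a bound.

Let $I$ be a real interval of length $1$. By the maximum principle, $\log|r(z)|\le\log\max_Ir+\sum G(z,z_k)$. Here $G$ is the Green function of the complement of $I$, and the sum is over the poles. Each term is $O(\operatorname{dist}(z,I)^{1/2})$. So $|r|\le e\max_Ir$ within distance $\mathrm{const}/n^2$ of $I$. By the Cauchy inequality, $r\ge\frac12\max_Ir$ on a subinterval of length $\mathrm{const}/n^2$.

Also $\rho_\nu(P)\ge\mathrm{const}\cdot P^2$. By \eqref{barnes}, $C_jx^{2h_3}$ varies on $I$ by a factor $e^{O(T\log T)}$. Therefore
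$$
\max_I\,C_jx^{2h_3}r\le e^{O(\sqrt N+T\log T)}\int_I\rho_0\,C_j\,x^{2h_3}r\,dP_3 .
$$
The first factor on the right is absorbed by any decrease of $R$ in \eqref{L1}. So $\sum_jC_j\|V_Y^j\|^2_R$ is bounded for some $R>1$, and $\Theta_Y$ is tame. Its components are continuous, so it is continuous.

An arbitrary pair of pants is a round one with an annulus attached. So Proposition \ref{gauss} and Lemma \ref{annulus} cover the general case.

\pt{The Ramond sector}
We now apply $\sA_+$ to the identity just proved, with $a_1$ in a compact segment of $i\R\setminus0$. Let $r_N$ now denote the coefficients of $\cR_+$, with all four components.

By tameness and \eqref{barnes}, $\la V^{j\dagger}V^j\ra=O(e^{CP^2})$ locally uniformly in $z_1,z_2$. Separate the two terms of \eqref{arcV} by monodromy; near $P=0$ the small denominator is compensated by the pole of $\Gamma(ba)$. We obtain
$$|r_N(t)|\le C^{N+1}e^{C|t|^2}$$
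on $\partial\Pi$. By the Phragm\'en--Lindel\"of principle, such a bound holds in all of $\Pi$. Moreover, $r_N$ is a polynomial in $t_1$ of degree $O(N)$. So the bound extends, with another $C$, from a segment to any bounded set of values of $t_1$. For small $x=z_2/z_1$ the factor $x^{-t^2/2}$ then justifies all the operations below.

Put $X_\pm=\frac14+\frac b2(t\pm a_2)$ and $u=ba_1/2$. By \eqref{arcI}, \eqref{arcV} and \eqref{key},
\begin{multline*}
\la\cI\ra_{R(t_1)}=Kg(a_1)\Gamma(ba_1)\Biggl[\ \int\limits_{b/2+i\R}k\,\cR_+\prod_\pm\frac{\Gamma(X_\pm-u)}{\Gamma(X_\pm+u)}\,\frac{dt}i\\
-\int\limits_{-b/2+i\R}k\,\cR_+\prod_\pm\frac{\Gamma(1-X_\pm-u)}{\Gamma(1-X_\pm+u)}\,\frac{dt}i\Biggr].
\end{multline*}
Move both contours to $i\R$; no poles are crossed. By the reflection formula, the difference of the two products equals
$$\pi^{-2}\cos(\pi bt)\sin(\pi ba_1)\prod_\pm\Gamma(X_\pm-u)\,\Gamma(1-X_\pm-u).$$

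Now use \eqref{shift} three times. The last product, times the numerator of the large fraction in $k$, is $(2\pi)^2b^{-2ba_1}$ times the numerator of $C^R$ at $ip_1=t_1$, $ip_3=t$. Further,
$$
\frac{\cos\pi bt}{\Gamma_0(b\pm2t)}=\frac1{2\,\Gamma_1(\pm2t)},\qquad
\frac{g(a_1)\Gamma(ba_1)\sin(\pi ba_1)\,b^{-2ba_1}}{\Gamma_0(Q\pm2a_1)}=\frac{\pi\,b^{bQ/2-1}}{\Gamma_1(Q\pm2t_1)} .
$$
The numerical factors cancel, and we arrive at
\begin{equation}\label{ramond}
\la\cI\ra_{R_{p_1}}=K\int_\R\rho_1(p)\,C^R(p_1,P_2,p)\,\la V_{p_1p}(\eta',z_1)V_{pp_1}(\eta,z_2)\ra\,dp .
\end{equation}

Both sides are holomorphic in $t_1=ip_1$ on any bounded part of $|\Re t_1|<Q/2$, provided $x$ is small. So \eqref{ramond} holds for every real $p_1$ and small $x$. By the Ward identities it holds for all matrix elements.

On a vector and its mirror image, the right side is, up to an elementary factor, the Laplace transform in $\log x$ of a positive measure. The left side is analytic on $0<x<1$. By Landau's theorem the integral converges, and the identity holds, on this whole interval.

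Summing over $p_1=\pm P_1$, we get the formula of Theorem \ref{kernel} in type $1$. It implies \eqref{L1} for these blocks, and Subsect.~\ref{tame} applies without change. Theorem \ref{kernel} is proved. \epf

\section{Proof of Theorem \ref{main}}\label{s:proof}

Part a) follows from Theorem \ref{kernel}, because sewing preserves tameness and continuity.

\pt{Capping a pair of pants}

\begin{lemma}\label{cap}
The amplitude $\Theta_Y$ is diagonal. Sew the amplitude of a cap $A$ to any of the three circles of $Y$. The result is $\doteq\cW(Y\cup A)$.
\end{lemma}

\pf By Theorem \ref{kernel} and Lemma \ref{annulus}, $\cl_{S_3}\Theta_Y\doteq\cW_{12}$ for arbitrary charts. Formula \eqref{thR} is diagonal at $S_3$. At $S_1$ it vanishes either on all diagonal operators or on all off-diagonal ones. Since $\cW_{12}$ is diagonal and nonzero, the second case holds.

By Lemma \ref{cardy},
$$\cl_{S_3}\cl_{S_2}\Theta_Y\doteq\cl_{S_2}\cW_{12}\doteq\cl_{S_3}\cW_{13}.$$
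Lemma \ref{inj} and continuity give $\cl_{S_2}\Theta_Y\doteq\cW_{13}$. The circle $S_1$ is treated in the same way.

A cap without holes is absorbed into $Y$ by Lemma \ref{annulus}. If the cap has holes, both sides of the assertion are blocks on a sphere. By the Ward identity, such a block is determined by its values with $\Omega$ in the holes. Inserting $\Omega$ fills the holes, and we return to the previous case. \epf

\pt{Proof of part b)}
Choose a boundary circle $S_0$ of $\Sigma$. Attach to it a round cap $A$ with one small round hole. Choose a spanning tree in the dual graph of the decomposition, rooted at the pants $Y$ that contain $S_0$.

By Lemma \ref{cap}, the capped $\Theta_Y$ is $\doteq\cW(Y\cup A)$. Compute this block with one arc that separates the other two circles of $Y$. It becomes a contraction of two caps, one at each of these circles. So the neighbors of $Y$ in the tree are now capped, and we repeat the step.

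When all pants have been treated, each remaining boundary circle of $\Sigma$ lies in a cap. Each internal circle outside the tree has caps on both sides, and there we apply Lemma \ref{cardy}. No integrals remain. What remains is the contraction of elementary blocks for some cut system of $\Sigma\cup A$. By Lemma \ref{open},
\begin{equation}\label{final}
Z_\Sigma\ \text{sewn with the cap }A\ \doteq\ \cW(\Sigma\cup A).
\end{equation}
The right side is nonzero and does not involve the pants. In particular, $Z_\Sigma\ne0$.

Let $Z$ and $Z'$ come from two decompositions, with any charts and any numbering of the circles. By \eqref{final}, there is a constant $\varkappa\ne0$ such that
$$\int(Z-\varkappa Z')[A(u)]\,\rho_\nu(P_0)\,dP_0=0\qquad\text{for all }u\in\cV .$$
Here $A(u)$ is the operator of the doubled cap with $u$ in the hole. Apply Lemma \ref{inj} to the blocks $X\mapsto(Z-\varkappa Z')[A(u)X]$; the hole provides the required boundary. Then take $u=\Omega$, for which $A(u)=r^{L_0}$. Since $Z$ and $Z'$ are diagonal, $Z=\varkappa Z'$ for almost all $P_0$. By continuity this holds for all $P_0$. \epf

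\pt{Proof of part c)}
Let $\cA$ be a Grassmann algebra. A super Riemann surface over $\cA$, with analytic boundary charts, is obtained from its body $\Sigma$ by composing the transition maps and the charts with holomorphic {\it surplace} contactomorphisms \cite{Ner}. These are finite products of factors $1+\alpha G(\eps)$ and $1+\alpha'L(X)$, where $\alpha$ and $\alpha'$ are odd and even monomials of positive degree. The mirror copy may be deformed independently.

Since $\Sigma$ has a boundary, it has a Stein neighborhood. There $H^1$ of the sheaves of spinors and of vector fields vanishes. By induction on the degree in $\cA$, we can remove the surplace factors from all transition maps. Only surplace changes $g_S$ of the boundary charts remain. They are unique up to a global surplace automorphism, which is a product of the above factors with global $\eps$ and $X$.

The $g_S$ act on analytic vectors of the labels by the same finite formulas. This action is projective, with a cocycle that depends only on $c$ (\cite{Ner}, Sect.~2). Define the amplitude of the supersurface as
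$$Z_\Sigma\circ\textstyle\bigotimes_S(g_S\otimes g_{\ov S}),$$
and use the same formula for superannuli. The coefficients of this amplitude are tame. By the Ward identities, a global automorphism multiplies it by an invertible even scalar, independent of the momenta. So it is well defined up to such scalars.

Now sew two circles, so that each component of the result has a boundary. The seam carries a surplace transformation. A splitting of the sewn supersurface is a global surplace automorphism of the cut one, and it removes this transformation from the seam. So compatibility with sewing reduces to the case of the bodies. There it follows from part b) and Lemma \ref{annulus}, since decompositions of the parts form a decomposition of the whole. \epf

\section{Final remarks}

\pt{Crossing and modular covariance}\label{crossing}
Take a sphere with four small round circles, or a torus with one. With round seams, $Z_\Sigma$ is the usual integral of structure constants times products of conformal blocks. Theorem \ref{main}.b says that any two channels are proportional, for all external states at once.

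In both channels, the derivative in the modulus is given by the same combination of Virasoro descendants of the external states. Hence, with the standard prefactors, the proportionality factor is locally constant in the modulus. So the crossing and modular equations hold in all sectors, with constant factors that depend only on $b$ and on the spin data.

\pt{What is not claimed}
The representation is projective, as in \cite{Ner89}, \cite{Ner}. We do not compute its cocycle. For a closed surface, part a) gives a finite partition function, and part b) applies after cutting along one circle. There is no amplitude for a disc, since $\cH_0$ contains no vacuum vector.

The proof uses unitarity, both for the existence of the measures $\mu_j$ and for convergence. It says nothing about complex $c$, or about the timelike theory with $c\le3/2$.

\end{document}
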